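# The optimal Johnson–Lindenstrauss dimension for k-means, k-median, subspace approximation and clustering by flats

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many rows a Gaussian matrix needs in order to preserve, within $1\pm\varepsilon$, the $\ell_z$ cost of every partition of a point set into $k$ clusters, each fitted by a flat of dimension $r-1$. For $k\ge2$ and failure probability $\delta$, the answer is
$$\Theta\Big(\varepsilon^{-2}\big(r\min(r,k)+r\log k+z+\log(1/\delta)\big)\Big).$$
The upper bound also holds for $k=1$. For $k$-means and $k$-median, this removes the $\log(1/\varepsilon)$ term from the bound of Makarychev, Makarychev and Razenshteyn. For subspace approximation, it improves $\tilde O(zr^2/\varepsilon^3)$ to $O((r+z)/\varepsilon^2)$. For $k$ lines, it answers an open question of Charikar and Waingarten, with no dependence on the number of points.

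## 1. Introduction

Let $X=(x_1,\dots,x_n)$ be points of $\mathbb R^d$, with repetitions allowed. Fix $j\ge0$ and $z\ge1$. For a partition $\mathcal P$ of $[n]$, put
$$\operatorname{cost}(X,\mathcal P)=\Big(\sum_{P\in\mathcal P}\min_F\sum_{i\in P}\operatorname{dist}(x_i,F)^z\Big)^{1/z},$$
where $F$ ranges over affine flats of dimension at most $j$. Minimising over partitions into at most $k$ parts gives $k$-median ($j=0,z=1$), $k$-means ($j=0,z=2$), flat approximation ($k=1$) and $k$-line approximation ($j=1$).

Throughout, $G$ is an $m\times d$ matrix with independent $N(0,1/m)$ entries, and $GX=(Gx_i)_i$. How large must $m$ be for these costs to be preserved?

### Previous and new bounds

The table is for constant failure probability, with $r=j+1$ and constant factors omitted. A dagger marks a result that preserves only the optimal value. All the new bounds hold for every partition simultaneously.

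| Problem | Best previous bounds | This paper |
|---|---|---|
| $k$ centres | $(\log k+z\log\frac1\varepsilon+z^2)/\varepsilon^2$ [MMR]; $(\log k+z\log\frac1\varepsilon)/\varepsilon^2$ † [CW] | $(\log k+z)/\varepsilon^2$ |
| One subspace or flat | $\tilde O(zj^2/\varepsilon^3)$ [CW] | $(j+z)/\varepsilon^2$ |
| $k$ lines | $(k\log\log n+z+\log\frac1\varepsilon)/\varepsilon^3$ † [CW] | $(\log k+z)/\varepsilon^2$ |
| $k$ flats | $r^2\log(r/\varepsilon)\log n/\varepsilon^3$ [KR] | $(r\min(r,k)+r\log k+z)/\varepsilon^2$ |
| All $k$ and $z$ at once | $r^2\log(r/\varepsilon)\log n/\varepsilon^3$ [KR] | $r\log(2+n/r)/\varepsilon^2$ |

For $z=2$ only, the projection-cost preserving sketches of Cohen et al. [CEMMP] also give $O(kr/\varepsilon^2)$. For $k$-means and $k$-median, the known lower bound is $\Omega(\varepsilon^{-2}\log k)$ [MMR], and the upper bound $O(\varepsilon^{-2}\log(k/\varepsilon))$ is still the one quoted in recent work [DK].

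Charikar and Waingarten [CW] ask whether $\operatorname{poly}(k\log\log n/\varepsilon)$ dimensions preserve the $k$-line cost of *all* partitions. They also remark that improving their cubic dependence on $1/\varepsilon$ seems to require significantly new ideas.

### Results

For integers $k,r\ge1$, real $z\ge1$ and $\delta\in(0,\frac12]$, set
$$D=r\min(r,k)+r\log k+z+\log(1/\delta).$$

**Theorem 1.** There are absolute constants $C,c,\varepsilon_0>0$ with the following properties. Let $r=j+1$ and $0<\varepsilon\le\frac12$.

(a) If $m\ge CD/\varepsilon^2$, then for every $X$, with probability at least $1-\delta$, every partition $\mathcal P$ into at most $k$ parts satisfies
$$(1-\varepsilon)\operatorname{cost}(X,\mathcal P)\le\operatorname{cost}(GX,\mathcal P)\le(1+\varepsilon)\operatorname{cost}(X,\mathcal P).$$

(b) Suppose that $\varepsilon\le\varepsilon_0$, $\delta\le\frac18$, and the conclusion of (a) holds for all $d$ and $X$. If $k\ge2$, then $m\ge cD/\varepsilon^2$. If $k=1$, then $m\ge c(r+\log(1/\delta))/\varepsilon^2$.

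Thus the bound is optimal for Gaussian matrices in all five parameters when $k\ge2$. For $k=1$ it is optimal whenever $z=O(r+\log(1/\delta))$; we do not claim optimality for larger $z$.

Part (a) follows from a statement about regression. A *$(k,r)$-design* is a subspace $U=\bigoplus_{P\in\mathcal P}U_P$ of $\mathbb R^n$, where $\mathcal P$ has at most $k$ parts and each $U_P\subseteq\mathbb R^P$ has dimension at most $r$. A sequence of vectors $(y_i)$ *follows* $U$ if each of its coordinate sequences belongs to $U$. Put
$$\Phi(X,U)=\min_{(y_i)\text{ following }U}\Big(\sum_i|x_i-y_i|^z\Big)^{1/z}.$$

**Theorem 2.** If $m\ge CD/\varepsilon^2$, then for every $X$, with probability at least $1-\delta$,
$$|\Phi(GX,U)-\Phi(X,U)|\le\varepsilon\,\Phi(X,U)\quad\text{for every $(k,r)$-design }U.$$

The cost of $\mathcal P$ is the infimum of $\Phi$ over designs on $\mathcal P$ in which each $U_P$ contains the constant vector. This family of designs is the same for $X$ and $GX$, so Theorem 1(a) follows. Dropping the condition on constants gives the same result for linear subspaces of dimension $r$.

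### Method

We start from an idea of Lotz [L], developed for persistent homology. He writes the squared radius of a smallest enclosing ball as a weighted variance, and hence as a positive combination of squared pairwise differences. Gordon's theorem controls those differences through their Gaussian width. The centre never has to be approximated.

The earlier bounds for flats approximate an optimal flat within $1+\varepsilon$ using input points, which costs extra powers of $1/\varepsilon$. We instead represent regression residuals *exactly* as averages of sparse vectors.

Section 3 extends Lotz's argument to flats. Section 4 removes the dependence on $n$. Sections 5 and 6 prove Theorem 2 for $z\ge2$ and $z<2$, and Section 7 proves the lower bound.

## 2. Preliminaries

The notation $\lesssim$ hides absolute constants. Put
$$\Delta(u,v)=\langle Gu,Gv\rangle-\langle u,v\rangle.$$
The Gaussian width of a set $K$ is $\omega(K)=\mathbb E\sup_{u\in K}\langle g,u\rangle$, with $g$ standard Gaussian. We use three standard facts (see [G, V]).

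* **Concentration.** An $L$-Lipschitz function $f$ of a standard Gaussian vector satisfies $\operatorname{Var}f\le L^2$ and $\Pr(f>\mathbb Ef+t)\le e^{-t^2/2L^2}$. The expected maximum of $N$ such functions exceeds their largest mean by at most $L\sqrt{2\log N}$.
* **Gordon's theorem.** For a set $K$ of unit vectors, $\sup_{u\in K}\big||Gu|-1\big|\le(\omega(K)+1+t)/\sqrt m$ with probability at least $1-2e^{-t^2/2}$.
* **Sudakov–Fernique.** If the $L_2$ increments of one centred Gaussian process are at most those of another, then so is its expected supremum.

The *distortion* $\xi$ of a family of subspaces is the supremum of $|\Delta(u,v)|$ over unit vectors $u,v$ in a common member. Since $\Delta$ is symmetric, it suffices to take $u=v$. The unit vectors in $N$ subspaces of dimension at most $h$ have width at most $\sqrt h+\sqrt{2\log N}$. Integrating Gordon's bound gives, for $p\ge1$,
$$(\mathbb E\xi^p)^{1/p}\lesssim\kappa+\kappa^2,\qquad\kappa=\sqrt{(h+\log N+p)/m}.\tag{1}$$

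**Weighted least squares.** Fix a design $U$ and weights $w_i>0$. For a sequence $Y=(y_i)$, write $\|Y\|_w^2=\sum w_i|y_i|^2$. Let $H$ be the $w$-orthogonal projection onto $U$, acting coordinatewise on sequences of vectors. Set
$$e(Y)=Y-HY,\qquad Q_w(Y)=\|e(Y)\|_w^2.$$
The quantity $Q_w(Y)$ is nondecreasing and concave in $w$. For every bilinear form $\mathsf B$ and every sequence $(y'_i)$ following $U$,
$$\sum_iw_i\,\mathsf B(e_i(Y),y'_i)=0.\tag{2}$$
Since $e_i(GX)=Ge_i(X)$, we have
$$\operatorname{Err}(w):=Q_w(GX)-Q_w(X)=\sum_iw_i\,\Delta(e_i(X),e_i(X)).$$

## 3. A Kirszbraun property for flats

For $r=1$ and $\alpha_i=1$, the following is the Kirszbraun intersection property used in [L].

**Theorem 3.** Let $x_i\in\mathbb R^d$, $y_i\in\mathbb R^m$ and $\alpha_i\in\mathbb R^r$ for $i\in[n]$. Suppose that $|\sum c_iy_i|\le\lambda|\sum c_ix_i|$ whenever $c$ has at most $r+1$ nonzero entries and $\sum c_i\alpha_i=0$. Then for every $d\times r$ matrix $M$ there is an $m\times r$ matrix $M'$ such that
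$$|y_i-M'\alpha_i|\le\lambda|x_i-M\alpha_i|\quad\text{for all }i.$$

*Proof.* By decreasing $r$, we may assume that the $\alpha_i$ span $\mathbb R^r$. For $S=\{i_0<\dots<i_r\}$, put $c^S_{i_l}=(-1)^l\det(\alpha_i:i\in S\setminus\{i_l\})$. Then $\sum_{i\in S}c_i^S\alpha_i=0$. For positive weights,
$$\min_N\sum_iw_i|x_i-N\alpha_i|^2=\frac{\sum_{|S|=r+1}\big(\prod_{i\in S}w_i\big)\big|\sum_{i\in S}c_i^Sx_i\big|^2}{\det\big(\sum_iw_i\alpha_i\alpha_i^T\big)}.\tag{3}$$
For scalar $x_i$, this classical identity follows by writing the squared distance to a subspace as a ratio of Gram determinants and applying Cauchy–Binet. Summing over coordinates gives the general case.

Apply (3) to both sequences. The hypothesis shows that
$$h(w)=\inf_{M'}\sum_iw_i\big(|y_i-M'\alpha_i|^2-\lambda^2|x_i-M\alpha_i|^2\big)\le0$$
for positive $w$. By concavity, $h\le0$ on the whole probability simplex. The minimax theorem gives
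$$\inf_{M'}\max_i\big(|y_i-M'\alpha_i|^2-\lambda^2|x_i-M\alpha_i|^2\big)\le0.$$
The infimum is attained because the $\alpha_i$ span. ∎

**Corollary 4.** Let $r=j+1$. If $m\ge C\varepsilon^{-2}(r\log(2+n/r)+\log(1/\delta))$, then with probability at least $1-\delta$, the inequalities of Theorem 1(a) hold for all $k$, all partitions and all $z\in[1,\infty]$ simultaneously.

*Proof.* By Gordon's theorem, $G$ preserves norms within $1\pm\varepsilon$ on the span of every $r+1$ input points. The nearest points to the $x_i$ on a given $j$-flat have the form $M\alpha_i$, where each $\alpha_i$ has first coordinate $1$. Theorem 3 gives a flat of dimension at most $j$ in $\mathbb R^m$ for which every distance grows by a factor of at most $1+\varepsilon$. Exchanging $X$ and $GX$, with $\lambda=(1-\varepsilon)^{-1}$, gives the other inequality. ∎

## 4. Residuals as averages of sparse vectors

In Sections 4–6, put $\gamma=\sqrt{D/m}$ and assume that $\gamma$ is below a small absolute constant. It suffices to prove Theorem 2 with error $O(\gamma)$.

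### 4.1 Reference subspaces

We split the data around an optimal solution, as in [CEMMP], and enlarge that solution greedily, in the spirit of [SW].

For a family $\mathcal F$ of linear subspaces, let $\operatorname{val}(\mathcal F)=\sum_i\operatorname{dist}(x_i,\bigcup\mathcal F)^z$. Let $\mathcal F_1$ minimise this value among families of at most $k$ subspaces of dimension at most $r$, and put $\Omega=\operatorname{val}(\mathcal F_1)$. A sequence following a design lies in $k$ such subspaces, so
$$\Omega\le\Phi(X,U)^z\quad\text{for every design }U.\tag{4}$$

Obtain $\mathcal F_{l+1}$ from $\mathcal F_l$ by adding $k$ such subspaces that decrease the value as much as possible. These decreases are nonincreasing in $l$ and sum to at most $\Omega$. Hence the $l$-th is at most $\Omega/l$.

At *level* $t\ge0$ we use $\mathcal D_t=\mathcal F_{2^t}$, which has at most $2^tk$ members. Put $\rho_{t,i}=\operatorname{dist}(x_i,\bigcup\mathcal D_t)$, which is nonincreasing in $t$. For any $(y_i)$ following any design,
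$$\sum_i\big(\rho_{t,i}^z-|x_i-y_i|^z\big)_+\le2^{-t}\Omega.\tag{5}$$
Fix a probability vector $\mu$ with $\rho_{0,i}^z=\Omega\mu_i$; it is arbitrary if $\Omega=0$. None of these objects depends on $G$.

For the rest of this section, fix a level $t$ with $\gamma_t:=2^{t/2}\gamma\le1$, and set
$$s=2^tr,\qquad p=2^{t+1}D.$$
Write $x_i=a_i+b_i$, where $a_i\in\bigcup\mathcal D_t$ and $|b_i|=\rho_i:=\rho_{t,i}$. Let $A=(a_i)$ and $B=(b_i)$.

### 4.2 The good event

For a tuple $I\in[n]^{4s+1}$, let $\xi(I)$ be the distortion of the family
$$\big\{V+\operatorname{span}(b_h:h\in I)\ :\ V\text{ is a sum of at most }16s\text{ members of }\mathcal D_t\big\}.$$
These subspaces have dimension at most $r\min(16s,2^tk)+4s+1\lesssim2^tD$. It suffices to consider sums of exactly $\min(16s,|\mathcal D_t|)$ members, and there are at most $k^{16s}$ of these. Thus (1) gives $(\mathbb E_G\,\xi(I)^p)^{1/p}\lesssim\gamma_t$.

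Define
$$\zeta_i=\big(\mathbb E_{J\sim\mu^{\otimes4s}}\,\xi(i,J)^p\big)^{1/p}.$$
By Markov's inequality, for an absolute constant $C_1$, the event
$$\mathcal E_t:\qquad\sum_i\mu_i\zeta_i^p\le(C_1\gamma_t)^p$$
has probability at least $1-e^{-p}$.

Now fix $G\in\mathcal E_t$. All further randomness in this section is auxiliary. The conclusions therefore hold for every design and every admissible choice of weights, including those that depend on $G$.

Call a finitely supported random vector $\tilde v$ *sparse* if it can be coupled with a random tuple $J\in[n]^{2s}$ so that:

* the law of $J$ is at most $(2k)^{2s}\mu^{\otimes2s}$ pointwise;
* always $\tilde v\in V+\operatorname{span}(b_h:h\in J)$ for some sum $V$ of at most $8s$ members of $\mathcal D_t$, where $V$ may be random.

**Lemma 5.** Let $\tilde v$ be sparse, with $v=\mathbb E\tilde v$ and $N^2=\mathbb E|\tilde v|^2$. For every $i$,
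$$|\Delta(v,v)|\lesssim\gamma_tN^2,\qquad|\Delta(v,b_i)|\lesssim\zeta_i\rho_iN,\qquad|\Delta(b_i,b_i)|\le\zeta_i\rho_i^2.$$

*Proof.* Let $(\tilde v',J')$ be an independent copy of $(\tilde v,J)$. Since $r\log(2k)\le D$,
$$\big(\mathbb E\,\xi(i,J,J')^2\big)^{1/2}\le(2k)^{4s/p}\zeta_i\le e^2\zeta_i.$$
By bilinearity, Cauchy–Schwarz and independence,
$$|\Delta(v,v)|=|\mathbb E\Delta(\tilde v,\tilde v')|\le\mathbb E\big[\xi(i,J,J')|\tilde v||\tilde v'|\big]\le e^2\zeta_iN^2.$$
This holds for every $i$, and $\min_i\zeta_i\le C_1\gamma_t$, which proves the first bound. The second follows from $|\Delta(\tilde v,b_i)|\le\xi(i,J,J')|\tilde v|\rho_i$. The third holds because $b_i$ lies in every subspace defining $\xi(i,\cdot)$. ∎

### 4.3 Unbiased representations

Write $\operatorname{Var}\tilde v=\mathbb E|\tilde v-\mathbb E\tilde v|^2$.

**Lemma 6.** Fix a design and positive weights $w$.

(i) There are random vectors $\tilde a_i$, each always in the span of at most $4s$ of the $a_h$, such that
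$$\mathbb E\tilde a_i=e_i(A),\qquad\sum_iw_i\operatorname{Var}\tilde a_i\le3\cdot2^{-t}Q_w(A).$$

(ii) Suppose that $w_i\rho_i^2\le6\Omega\mu_i$ for all $i$. Then there are random vectors $\tilde b_i$ such that
$$\mathbb E\tilde b_i=(HB)_i,\qquad\sum_iw_i\operatorname{Var}\tilde b_i\le12\cdot2^{-t}\Omega.$$
Each $\tilde b_i$ lies in the span of $s$ vectors $b_h$, whose indices are independent with law at most $2k\mu$.

*Proof.* We begin with a form of Maurey's empirical method. Fix a part $P$ and a $w$-orthonormal basis $(u_l)$ of $U_P$, extended by zero outside $P$. Let $Y=(y_h)$ be a sequence and $\nu$ a probability vector with $w_h|y_h|^2\le K\nu_h$ for $h\in P$. Draw $h_1,\dots,h_s$ independently from $\nu$, and for $i\in P$ put
$$\tilde y_i=\sum_lu_l(i)\,\frac1s\sum_{q=1}^s\frac{w_{h_q}u_l(h_q)}{\nu_{h_q}}\,y_{h_q}.$$
Then $\mathbb E\tilde y_i=(HY)_i$. By orthonormality,
$$\sum_{i\in P}w_i\operatorname{Var}\tilde y_i\le\frac1s\sum_l\sum_{h:\nu_h>0}\frac{w_h^2u_l(h)^2|y_h|^2}{\nu_h}\le\frac{Kr}s=2^{-t}K.\tag{6}$$

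For (ii), take $Y=B$ and
$$\nu=\frac{\mu\mathbf 1_P+\mu/k}{\mu(P)+1/k}\le2k\mu,\qquad K=6\Omega\big(\mu(P)+1/k\big).$$
These values of $K$ sum to at most $12\Omega$ over the parts.

For (i), work in one part $P$, and let $Q$ be its contribution to $Q_w(A)$. We claim that the span $V$ of some set of at most $2r$ of the $a_i$ satisfies
$$\sum_{i\in P}w_i\operatorname{dist}(a_i,V)^2\le2Q.\tag{7}$$
This is the volume sampling bound of [DRVW, GS], whose proof we recall. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\sum_{i\in P}w_ia_ia_i^T$. If its rank is at most $2r$, the claim is trivial. Otherwise, choose $2r$ indices with probability proportional to the Gram determinant of the vectors $\sqrt{w_i}a_i$. By Cauchy–Binet, the expected left side of (7) is $(2r+1)E_{2r+1}/E_{2r}$, where $E_q$ is the $q$-th elementary symmetric polynomial in the $\lambda_l$. Every monomial of $E_{2r+1}$ has at least $r+1$ indices exceeding $r$, so
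$$(r+1)E_{2r+1}\le E_{2r}\sum_{l>r}\lambda_l.$$
Finally, $\sum_{l>r}\lambda_l\le Q$ because $HA$ has rank at most $r$ on $P$. This proves (7).

Let $\Pi$ be the orthogonal projection onto $V$, and put
$$y_i=a_i-\Pi(HA)_i=(a_i-\Pi a_i)+\Pi e_i(A).$$
On $P$ we have $e(Y)=e(A)$ and $\sum_{i\in P}w_i|y_i|^2\le3Q$. Apply (6) with $K=3Q$ and $\nu_h\propto w_h|y_h|^2$ on $P$ (any $\nu$ if these all vanish). Set $\tilde a_i=y_i-\tilde y_i$. Since $y_h\in a_h+V$, this vector is spanned by at most $2r+s+1\le4s$ of the $a_h$. ∎

## 5. Proof of Theorem 2 for $z\ge2$

The next lemma is what makes the dependence on $r$ and $z$ additive.

**Lemma 7.** Let $|u_i|\le1$, let $\mu$ be a probability vector, and let $p>1$ have conjugate exponent $q$. Suppose that $\kappa=\sqrt{(r+p)/m}\le1$. With probability at least $1-e^{-p}$,
$$\big|\|GV\|_F^2-\|V\|_F^2\big|\lesssim\kappa\,\|f\|_{L_q(\mu)}$$
for all $f\ge0$ and all $d\times r$ matrices $V$ with $VV^T\preceq\sum_i\mu_if_iu_iu_i^T$.

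*Proof.* By homogeneity, consider the set $\mathcal V$ of such matrices with $\|f\|_{L_q(\mu)}\le1$. Let $Z$ be the supremum of the left side over $\mathcal V$. By Hölder's inequality, for every matrix $L$ and every $V\in\mathcal V$,
$$\|LV\|_F^2\le N(L):=\Big(\sum_i\mu_i|Lu_i|^{2p}\Big)^{1/p}.$$
In particular $\|V\|_F\le1$. The moment bound $\|\chi_r^2\|_p\lesssim r+p$ gives $\mathbb EN(\Gamma L)\lesssim(r+p)N(L)$ for a standard Gaussian matrix $\Gamma$ with $r$ rows. Similarly, $\mathbb EN(G)\lesssim1$.

Let $G'$ be an independent copy of $G$. Then $G_1=(G+G')/\sqrt2$ and $G_2=(G-G')/\sqrt2$ are independent copies of $G$. By Jensen's inequality,
$$\mathbb EZ\le\mathbb E\sup_{\mathcal V}\big|\|GV\|_F^2-\|G'V\|_F^2\big|=2\,\mathbb E\sup_{\mathcal V}|\langle G_1V,G_2V\rangle|.$$

Fix $G_2$, and write $W=G_2V$ and $\Lambda=1+N(G_2)$. Multiplying $V$ on the right by an orthogonal matrix preserves both $\mathcal V$ and the inner product above. So we may assume that $V^TV+W^TW$ is diagonal. Its trace is at most $\Lambda$. Rounding its entries up gives
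$$V^TV+W^TW\preceq S^2,\qquad S=\sqrt{\Lambda/r}\,\operatorname{diag}(\sqrt{n_1},\dots,\sqrt{n_r}),$$
for positive integers $n_l$ with sum at most $2r$. There are at most $4^r$ choices of $S$, and each has $\|S\|_F^2\le2\Lambda$.

For two matrices $V,V'$ with the same $S$,
$$\|WV^T-W'V'^T\|_F\le\|(W-W')S\|_F+\|(V-V')S\|_F.$$
Sudakov–Fernique therefore compares the process $\sqrt m\langle G_1,WV^T\rangle$ on this class with
$$\sqrt2\,\big(\operatorname{tr}(\Gamma_1VS)+\operatorname{tr}(\Gamma_2WS)\big),$$
where $\Gamma_1,\Gamma_2$ are independent standard Gaussian matrices with $r$ rows. Its expected supremum is thus at most
$$\sqrt2\,\|S\|_F\,\mathbb E\big(\sqrt{N(\Gamma_1)}+\sqrt{N(\Gamma_2G_2)}\big)\lesssim\Lambda\sqrt{r+p}.$$
Each such supremum is $\Lambda$-Lipschitz in $\sqrt mG_1$. Taking the maximum over the classes and both signs adds $O(\Lambda\sqrt r)$. Averaging over $G_2$ gives $\mathbb EZ\lesssim\kappa$.

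Finally, let
$$Z'=\sup_{\mathcal V}\Big|\sqrt{1+\|GV\|_F^2}-\sqrt{1+\|V\|_F^2}\Big|.$$
Then $Z'\le Z\le Z'(Z'+2\sqrt2)$, and $Z'$ is $m^{-1/2}$-Lipschitz in $\sqrt mG$. Concentration completes the proof. ∎

Work at level $t=0$, so that $p=2D$. Assume $\mathcal E_0$ and the conclusion of Lemma 7 for $u_i=b_i/\rho_i$, with $u_i=0$ if $\rho_i=0$. These fail with total probability at most $2e^{-2D}\le\delta$.

Fix a design and write $\Phi=\Phi(X,U)$. Let $q_0\in(1,\infty]$ be conjugate to $z/2$. Duality and the minimax theorem give, for any sequence $Y$,
$$\Phi(Y,U)^2=\sup\{Q_w(Y):w>0,\ \|w\|_{q_0}\le1\}.\tag{8}$$
Here concavity permits the restriction to positive weights. It suffices to show that $|\operatorname{Err}(w)|\lesssim\gamma\Phi^2$ for every such $w$.

By Hölder's inequality and (4), $\|B\|_w^2\le\Omega^{2/z}\le\Phi^2$. Hence $Q_w(A)\le4\Phi^2$. Since $z\le p$, we also have
$$\sum_iw_i\rho_i^2\zeta_i^2\le\Omega^{2/z}\|\zeta\|_{L_z(\mu)}^2\lesssim\gamma^2\Phi^2.\tag{9}$$

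By (2),
$$\operatorname{Err}(w)=\sum_iw_i\Big[\Delta(e_i(A),e_i(A))+2\Delta(e_i(A),b_i)+\Delta(b_i,b_i)-\Delta((HB)_i,(HB)_i)\Big].$$
The vectors $\tilde a_i$ of Lemma 6(i) are sparse, and $\sum_iw_i\mathbb E|\tilde a_i|^2\le4Q_w(A)$. Lemma 5, (9) and Cauchy–Schwarz bound each of the first three sums by $O(\gamma\Phi^2)$.

For the fourth sum, fix a part $P$ and a $w$-orthonormal basis $(\psi_l)$ of $U_P$. Let $V_P$ have columns $\sum_{h\in P}w_h\psi_l(h)b_h$, padded with zero columns to make $r$ in all. Then
$$\sum_{i\in P}w_i\Delta((HB)_i,(HB)_i)=\|GV_P\|_F^2-\|V_P\|_F^2.$$
Bessel's inequality gives
$$V_PV_P^T\preceq\sum_{h\in P}w_hb_hb_h^T=\Omega^{2/z}\sum_{h\in P}\mu_hf_hu_hu_h^T,$$
where $f_h=w_h\mu_h^{2/z-1}$ on the support of $\mu$, and $f_h=0$ elsewhere.

We have $\|f\|_{L_q(\mu)}\le\|f\|_{L_{q_0}(\mu)}\le\|w\|_{q_0}\le1$. Therefore
$$\sum_P\|f\mathbf 1_P\|_{L_q(\mu)}\le k^{1/p}\le e.$$
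Lemma 7 bounds the fourth sum by $O(\gamma\Omega^{2/z})=O(\gamma\Phi^2)$. This proves Theorem 2 for $z\ge2$. ∎

## 6. Proof of Theorem 2 for $1\le z<2$

Here the cost is an infimum of weighted least squares problems, and the weights can be arbitrarily large. We truncate them at each level and compare consecutive levels. The distortion at level $t$ grows like $2^{t/2}$, while the cost affected decays like $2^{-t}$. The errors are therefore summable, and no $\log(1/\varepsilon)$ appears.

Let $T=\lceil\log_2(1/\gamma)\rceil$, so that $2^{-T}\le\gamma$ and $\gamma_T\le\sqrt{2\gamma}\le1$. Assume $\mathcal E_0,\dots,\mathcal E_T$. The failure probability is at most $\sum_te^{-2^{t+1}D}\le\delta$. Fix a design, and abbreviate $Q_w=Q_w(X)$ and $\Phi=\Phi(X,U)$.

### 6.1 Changing the weights

**Lemma 8.** Let $t\le T$, and let $w>0$ satisfy $w_i\rho_{t,i}^2\le6\Omega\mu_i$ for all $i$. Let either $0<w'\le w$, or $w'=0$ with the convention $Q_0=\operatorname{Err}(0)=0$. Then $|\operatorname{Err}(w)-\operatorname{Err}(w')|\lesssim\gamma_tR$, where
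$$R=(Q_w-Q_{w'})+\sum_i(w_i-w'_i)\rho_{t,i}^2+2^{-t}(Q_w+\Omega).$$

*Proof.* Use the notation of level $t$, and put $d_i=w_i-w'_i$. Let $e_i,e'_i$ be the residuals of $X$ for $w,w'$. If $w'=0$, omit all terms involving $e'$.

The sequence $e-e'$ follows $U$. Thus (2), for the weights $w'$, gives
$$\operatorname{Err}(w)-\operatorname{Err}(w')=\sum_id_i\Delta(e_i,e_i)+\sum_iw'_i\Delta(e_i-e'_i,e_i-e'_i),\tag{10}$$
$$Q_w-Q_{w'}=\sum_id_i|e_i|^2+\sum_iw'_i|e_i-e'_i|^2.\tag{11}$$

Write $e_i=b_i+g_i$, where $g_i=e_i(A)-(HB)_i$. We have $Q_w(A)\le2Q_w+12\Omega$. So Lemma 6 provides $\tilde g_i=\tilde a_i-\tilde b_i$ with
$$\mathbb E\tilde g_i=g_i,\qquad\sum_iw_i\operatorname{Var}\tilde g_i\lesssim2^{-t}(Q_w+\Omega).$$
Construct $\tilde g'_i$ independently for $w'$; it satisfies the same bound with weights $w'$ on the left. The vector $\tilde g_i-\tilde g'_i$ is sparse and has mean $e_i-e'_i$. The vector $\tilde g_i$ is also sparse, after padding its index tuple with samples from $\mu$.

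Put $N_i^2=\mathbb E|\tilde g_i|^2$. By (11) and $|g_i|^2\le2|e_i|^2+2\rho_i^2$,
$$\sum_id_iN_i^2\lesssim R,\qquad\sum_iw'_i\,\mathbb E|\tilde g_i-\tilde g'_i|^2\lesssim R.$$
Lemma 5 now bounds the second sum in (10) by $O(\gamma_tR)$. For the first sum, it gives
$$|\Delta(e_i,e_i)|\lesssim\gamma_tN_i^2+\zeta_i\rho_iN_i+\zeta_i\rho_i^2\lesssim\gamma_t(N_i^2+\rho_i^2)+\zeta_i^2\rho_i^2/\gamma_t.$$

It remains to sum the last term. With $\Gamma=2C_1\gamma_t$ we have $\zeta_i^2\le\Gamma^2(1+(\zeta_i/\Gamma)^p)$. The event $\mathcal E_t$ and the bound $d_i\rho_i^2\le6\Omega\mu_i$ give
$$\sum_id_i\rho_i^2\zeta_i^2\le\Gamma^2\Big(\sum_id_i\rho_i^2+6\Omega\,2^{-p}\Big)\lesssim\gamma_t^2R,$$
because $p\ge t$. ∎

### 6.2 A variational formula

Put $\beta=1-z/2\in(0,\frac12]$. For $\sigma>0$ and $u\ge0$, define the function familiar from reweighted least squares,
$$\varphi(\sigma,u)=\tfrac z2\sigma^{z-2}u^2+\beta\sigma^z.$$
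Its derivative in $\sigma$ is $\beta z\sigma^{z-3}(\sigma^2-u^2)$. Hence it decreases on $(0,u]$, and $\inf_\sigma\varphi(\sigma,u)=u^z$. Moreover,
$$\varphi(\sigma,u)-u^z\ge4\beta\sigma^z\quad\text{if }u\ge3\sigma.\tag{12}$$
To see this, put $y=(u/\sigma)^2$. For $y\ge1$,
$$(1-\beta)y+\beta-y^{1-\beta}\ge\beta(\sqrt y-1)^2.$$
Indeed, both sides and their first derivatives vanish at $1$, and their second derivatives satisfy $\beta(1-\beta)y^{-1-\beta}\ge\frac\beta2y^{-3/2}$.

For $\sigma\in(0,\infty)^n$, let $w_i=\sigma_i^{z-2}$ and
$$\Psi(Y,\sigma)=\tfrac z2Q_w(Y)+\beta\sum_i\sigma_i^z.$$
Exchanging the two infima gives $\Phi(Y,U)^z=\inf_\sigma\Psi(Y,\sigma)$.

### 6.3 Summing over levels

Fix any $\sigma\in(0,\infty)^n$. For $0\le t\le T$, define
$$\sigma_i^t=\max(\sigma_i,\rho_{t,i}/6),\qquad w_i^t=(\sigma_i^t)^{z-2},\qquad Q^t=Q_{w^t},$$
$$I_t=\{i:\sigma_i<\rho_{t,i}/6\},\qquad L_t=\beta\sum_{i\in I_t}(\sigma_i^t)^z.$$
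The weights $w^t$ are nondecreasing in $t$, and $w_i^t\rho_{t,i}^2\le6\rho_{t,i}^z\le6\Omega\mu_i$. Let
$$\eta=\Psi(X,\sigma^T)-\Phi^z\ge0.$$

We first show that
$$L_t\le2^{-t}\Omega+\eta/4.\tag{13}$$
Let $e_i$ be the residuals of $X$ for $w^T$. The numbers $\eta_i=\varphi(\sigma_i^T,|e_i|)-|e_i|^z$ are nonnegative. Their sum is at most $\eta$, since $\sum|e_i|^z\ge\Phi^z$. Take $i\in I_t$.

* If $|e_i|\le\rho_{t,i}/2$, then $\beta(\sigma_i^t)^z\le\rho_{t,i}^z-|e_i|^z$. By (5), these terms sum to at most $2^{-t}\Omega$.
* Otherwise $|e_i|>3\sigma_i^t$. Since $\sigma_i^T\le\sigma_i^t$, monotonicity and (12) give $\beta(\sigma_i^t)^z\le\eta_i/4$.

This proves (13).

Next we bound the three terms in Lemma 8. Outside $I_t$ we have $\sigma_i^t=\sigma_i^T$. Since $\Psi(X,\sigma^t)\ge\Phi^z$, it follows that $\frac z2(Q^T-Q^t)\le\eta+L_t$. Hence
$$Q^t-Q^{t-1}\le2(\eta+L_{t-1})\quad(t\ge1),\qquad Q^t\le Q^T\le2(\Phi^z+\eta)\quad(t\ge0).$$

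The difference $w^t-w^{t-1}$ vanishes outside $I_{t-1}$. For $i\in I_{t-1}$, write $a=\sigma_i^t\le a'=\sigma_i^{t-1}$. Then $\rho_{t,i}\le6a$, so
$$(w_i^t-w_i^{t-1})\rho_{t,i}^2\le36a^z\big(1-(a/a')^{2\beta}\big)\le72\beta a^z\log(a'/a)\le36\beta(a')^z.$$
These terms sum to at most $36L_{t-1}$.

Apply Lemma 8 to $(w^0,0)$ at level $0$, and to $(w^t,w^{t-1})$ at each level $t\ge1$. Using (4) and (13),
$$|\operatorname{Err}(w^T)|\lesssim\sum_{t=0}^T\gamma_t(2^{-t}\Phi^z+\eta)\lesssim\gamma\Phi^z+\sqrt\gamma\,\eta.$$
As $\gamma$ is small, there is an absolute constant $C_2$ such that
$$|\Psi(GX,\sigma^T)-\Psi(X,\sigma^T)|\le C_2\gamma\Phi^z+\eta/2.\tag{14}$$

### 6.4 Conclusion

Truncation decreases the weights. So, for any sequence $Y$,
$$\Psi(Y,\sigma^T)\le\Psi(Y,\sigma)+L_T\le\Psi(Y,\sigma)+\gamma\Phi^z+\eta/4.\tag{15}$$

For every $\sigma$, (14) and (15) give
$$\Psi(GX,\sigma)\ge(\Phi^z+\eta)-(C_2\gamma\Phi^z+\eta/2)-(\gamma\Phi^z+\eta/4)\ge\big(1-(C_2+1)\gamma\big)\Phi^z.$$
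Taking the infimum bounds $\Phi(GX,U)^z$ from below.

For the upper bound, let $\tau>0$ and choose $\sigma$ with $\Psi(X,\sigma)\le\Phi^z+\tau$. Then (15), applied to $X$, gives $\eta\le\frac43(\tau+\gamma\Phi^z)$. By (14),
$$\Phi(GX,U)^z\le\Psi(GX,\sigma^T)\le\big(1+(C_2+2)\gamma\big)\Phi^z+2\tau.$$
Let $\tau\to0$ and take $z$-th roots. This completes the proofs of Theorem 2 and Theorem 1(a). ∎

## 7. The lower bound

Notation in this section is independent of Sections 4–6. In particular, $e_0,e_1,\dots$ are orthonormal vectors. For a compact set $K$ of unit vectors orthogonal to $e_0$, and $0<\theta\le1$, put
$$Y_\theta=\min_{u\in K}\frac{|G(e_0+\theta u)|}{\sqrt{1+\theta^2}}.$$

**Lemma 9.** Suppose that $\omega=\omega(K)\ge1$, $\theta\omega\le\sqrt m/4$ and $\Pr(Y_\theta\ge1-a)\ge\frac12$. Then $\theta\omega/8\le a\sqrt m+1$.

*Proof.* Condition on $Ge_0$. For $u\perp e_0$, the component of $Gu$ along $Ge_0$ is $\langle g,u\rangle/\sqrt m$. Here $g$ is standard Gaussian and independent of the other $m-1$ components.

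Choose $u\in K$ attaining $S=\max_{u\in K}\langle-g,u\rangle$. We have $\mathbb ES=\omega$, $\mathbb ES^2\le\omega^2+1\le2\omega^2$ and $\mathbb E|Ge_0|\ge\frac12$. Therefore
$$\mathbb E|G(e_0+\theta u)|^2=\mathbb E\Big(|Ge_0|-\frac{\theta S}{\sqrt m}\Big)^2+\theta^2\frac{m-1}m\le1+\theta^2-\frac{\theta\omega}{2\sqrt m}.$$
Thus $\mathbb EY_\theta\le1-\theta\omega/(8\sqrt m)$. Also $\operatorname{Var}Y_\theta\le1/m$, so the one-sided Chebyshev inequality gives $1-a\le\mathbb EY_\theta+1/\sqrt m$. ∎

Now assume the hypothesis of Theorem 1(b).

**Step 1: the terms $\log(1/\delta)$ and $r$.** By approximating the uniform measure on the sphere of $\mathbb R^r$, choose a centrally symmetric finite sequence $X$ for which $(\sum_i|\langle x_i,v\rangle|^z)^{1/z}$ is positive and varies by a factor of at most $1+\varepsilon$ over unit vectors $v$. By symmetry and convexity, its minimum is the cost of the one-part partition.

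Fitting $GX$ with $G(v^\perp)$ costs at most $(1+\varepsilon)|Gv|$ times as much. So, with probability at least $1-\delta$,
$$|Gv|\ge1-2\varepsilon\quad\text{for all unit }v\in\mathbb R^r.\tag{16}$$

In particular, the ball of radius $1-3\varepsilon$ has measure at most $\delta$ under $N(0,I_m/m)$. It has measure at least $\frac12$ under $N(0,(1-3\varepsilon)^2I_m/m)$. The relative entropy of the second law with respect to the first is $O(\varepsilon^2m)$. By data processing, it is at least $\frac12\log(1/\delta)-\log2\ge\frac16\log(1/\delta)$. Hence
$$\varepsilon^2m\gtrsim\log(1/\delta)\ge1.\tag{17}$$

We record the following consequence:
$$\text{if }\Pr(Y_\theta\ge1-2\varepsilon)\ge\tfrac12\text{ for each }\theta\in(0,1],\text{ then }\omega(K)^2\lesssim\varepsilon^2m.\tag{18}$$
For $\omega<1$, this follows from (17). Otherwise, use Lemma 9 with $\theta=\min(1,\sqrt m/(4\omega))$. It gives $\min(\omega,\sqrt m/4)\lesssim\varepsilon\sqrt m$. If $\varepsilon_0$ is small, the minimum must be $\omega$.

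For $r\ge2$, apply (18) to the unit sphere of $e_0^\perp\subset\mathbb R^r$, using (16). Together with (17), this gives $\varepsilon^2m\gtrsim r$ for all $r$, and settles the case $k=1$.

The remaining steps use *pinning*. Suppose a cluster consists of $N$ copies of each of $r$ affinely independent points, together with finitely many fixed further points. As $N\to\infty$, its cost tends to the cost of fitting it by the affine hull of those $r$ points. This is because a flat of bounded cost passes within $O(N^{-1/z})$ of each of them.

Let $q_1,\dots,q_r$ be the vertices of a simplex in $\mathbb R^j$ with centroid $0$.

**Step 2: the terms $r\min(r,k)+r\log k$.** Step 1 suffices for $k\le2$, so let $k\ge3$. Put $h=\min(r,k-2)$ and $b=\lfloor(k-2)/h\rfloor$.

Work in the orthogonal sum of $\mathbb R^j$, $\mathbb Re_0$ and $hb$ further spaces of dimension $\max(j,1)$. In each further space, choose a finite $\frac12$-net of the unit sphere if $j\ge1$, and one unit vector if $j=0$. Each chosen set lies in a $j$-flat. Divide these sets into $h$ groups of $b$, with unions $K_1,\dots,K_h$. Put $K_l=\{0\}$ for $h<l\le r$.

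For $l\le h$ we have $\omega(K_l)^2\gtrsim j+\log b$. Thus the set of unit vectors $K=h^{-1/2}(K_1+\dots+K_h)$ satisfies
$$\omega(K)^2\gtrsim h(j+\log b).$$

Given $\theta$, let $X$ consist of $N$ copies of each point $Mq_l+v$, for $l\le r$ and $v\in K_l$, and one copy of $x_*=-\frac{\sqrt h}{r\theta}e_0$.

For any choice of $v_l\in K_l$, form a cluster from $x_*$ and all copies of the $r$ points $Mq_l+v_l$. The other points lie in at most $hb+1\le k-1$ flats of dimension at most $j$. They can be clustered at zero cost, both before and after applying $G$.

The centroid of the $r$ chosen points differs from $x_*$ by
$$y=\frac{\sqrt h}{r\theta}(e_0+\theta u),\qquad u=h^{-1/2}\sum_lv_l\in K.$$
So the projected cost of this partition is at most $|Gy|$.

As $M\to\infty$, the distance from $x_*$ to the affine hull of the chosen points tends to $|y|$. Indeed, the affine coefficients of the nearest point must tend to $(1/r,\dots,1/r)$. By pinning, for large $M$ and then large $N$, the original cost is at least $|y|/(1+\varepsilon)$ for all of the finitely many choices.

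Hence $\Pr(Y_\theta\ge1-2\varepsilon)\ge1-\delta$. By (18) and Step 1,
$$\varepsilon^2m\gtrsim r+h(j+\log b)\gtrsim r\min(r,k)+r\log k.$$
To check the last inequality when $k-2\ge r$, note that the middle expression is $r^2+r\log b$, and $k\le6rb$. When $k-2<r$, we have $j\ge r/2$ and $h\ge k/3$, so the middle expression is at least $rk/6$.

**Step 3: the term $z$, for $k\ge2$.** By (17), we may assume that $z$ exceeds a large absolute constant. The same holds for $m$ if $\varepsilon_0$ is small. Put $\ell=\lfloor\min(z,m)\rfloor$, $n=2^\ell$ and $K=\{e_1,\dots,e_n\}$. Then $1\le\omega(K)\le\sqrt{2\ell}$ and $\omega(K)\gtrsim\sqrt\ell$. Let $\theta\le1/40$ be a small absolute constant, and put $R=\sqrt{1+\theta^{-2}}$.

In $\mathbb R^j\oplus\operatorname{span}(e_0,\dots,e_n)$, take the points $e_1,\dots,e_n$, and $N$ copies of each $q_l$ and each $q_l-e_0/\theta$. For each $i$, consider the partition with one part consisting of $e_i$ and all copies of the points $q_l-e_0/\theta$, and the other part containing everything else. By pinning, the $z$-th power of its cost tends to $n-1+R^z$. The $z$-th power of its projected cost is at most
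$$\sum_{i'\ne i}|Ge_{i'}|^z+|G(e_i+e_0/\theta)|^z,$$
where $i'$ ranges over $[n]$.

Let $\kappa=4\sqrt{\ell/m}\le4$ and $a=1-2\varepsilon\ge\frac12$. By concentration, $\max_{i\ge1}|Ge_i|\le1+\kappa$ except with probability at most $2^\ell e^{-8\ell}\le\frac18$. So, for large $N$, with probability at least $\frac34$,
$$a^z(n-1+R^z)\le(n-1)(1+\kappa)^z+R^zY_\theta^z.$$

If $Y_\theta<a$, this implies
$$a^{z-1}(a-Y_\theta)\le a^z-Y_\theta^z\le n\theta^z\,z\,5^{z-1}(\kappa+2\varepsilon).$$
Since $n\le2^z$ and $z\le2^z$, we obtain
$$a-Y_\theta\le(40\theta)^z(\kappa+2\varepsilon)\le1600\theta^2(\kappa+2\varepsilon).$$
Thus $Y_\theta\ge1-4\varepsilon-1600\theta^2\kappa$ with probability at least $\frac34$. Lemma 9 gives
$$\theta\,\omega(K)/8\le4\varepsilon\sqrt m+6400\theta^2\sqrt\ell+1.$$

For a small enough absolute $\theta$, the middle term is at most half the left side. By (17), $\ell\lesssim\varepsilon^2m$. For small $\varepsilon_0$ this forces $\ell<m$. Hence $\ell=\lfloor z\rfloor$, and $z\lesssim\varepsilon^2m$.

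The three steps together prove Theorem 1(b). ∎
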